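\documentclass[a4paper,twoside]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\RG}{\mathrm{R}\Gamma}
\newcommand{\Db}{\mathbf{D}^b}
\DeclareMathOperator{\KTh}{K}
\DeclareMathOperator{\HF}{H}
\DeclareMathOperator{\Sha}{Sha}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\fib}{fib}
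\DeclareMathOperator{\Syn}{Syn}

\begin{document}

\title[The equivariant BSD formula over function fields]{The equivariant Birch and Swinnerton-Dyer formula over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the equivariant Birch and Swinnerton-Dyer conjecture of Burns, Kakde and Kim over global function fields is equivalent to the finiteness of the Tate--Shafarevich group. The reduction, the ramification and the characteristic are arbitrary.
\end{abstract}

\maketitle

\section{Introduction}

Let $A$ be an abelian variety over the function field $K$ of a smooth projective curve $X$ over a finite field of characteristic $p$. Fix a non-empty finite set $S$ of places that contains the places of bad reduction, and write $L_S(A,s)$ for the Hasse--Weil $L$-function without the Euler factors in $S$. Suppose that one primary component of the Tate--Shafarevich group $\Sha(A/K)$ is finite. A theorem of Kato and Trihan \cite{KT}, which completes work of Tate, Milne, Schneider and Bauer, then says that the whole group is finite, that the order of $L_S(A,s)$ at $s=1$ is the rank of $A(K)$, and that the leading coefficient is
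$$
L_S^*(A,1)=\frac{\#\Sha(A/K)\cdot\operatorname{Reg}(A/K)\cdot[\prod_{v\in S}A(K_v):V]}{\#A(K)_{\mathrm{tors}}\cdot\#A^t(K)_{\mathrm{tors}}}\cdot\frac{\#\HF^0(X,\mathcal{E})}{\#\HF^1(X,\mathcal{E})}.
$$
Here $V$ is a small open subgroup of $\prod_{v\in S}A(K_v)$. The vector bundle $\mathcal{E}$ is the Lie algebra of $A$ outside $S$ and the lattice tangent to $V$ along $S$.

Now let $L/K$ be a finite Galois extension with group $G$, unramified outside $S$. Each term of this formula has a counterpart in the relative $\KTh$-group $\KTh_0(\Z[G],\mathbb{R}[G])$, which for trivial $G$ is $\mathbb{R}^\times/\{\pm1\}$. The leading coefficients of the twists of $L_S(A,s)$ by the characters of $G$ form an element $L_S^*(A_{L/K},1)$ of $\KTh_1(\mathbb{R}[G])$. If the analogues of $V$ and $\mathcal{E}$ over $L$ are chosen cohomologically trivial, the two fractions become Euler characteristics of perfect complexes. Burns, Kakde and Kim \cite[Conjecture~4.3]{BKK} conjecture that $\Sha(A/L)$ is finite, that the order of vanishing of each twist is the corresponding multiplicity in $A^t(L)\otimes\mathbb{C}$, and that
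\begin{equation}\label{eq:BKK}
\partial L_S^*(A_{L/K},1)=\chi_G^{\mathrm{BSD}}(A,V)-\chi_G^{\mathrm{coh}}(A,V)+\chi_G^{\mathrm{sgn}}(A).
\end{equation}
The first term on the right belongs to a Selmer complex trivialised by the height pairing, and the second to the dual of the cohomology of $\mathcal{E}$. The third, of order at most $2$, accounts for the sign by which the height pairing differs from a cup product. This is the function field version of the equivariant Tamagawa number conjecture for abelian varieties.

Assuming the finiteness of $\Sha(A/L)$, they prove the assertion on the orders of vanishing, and they prove \eqref{eq:BKK} up to a torsion element of $\KTh_0(\Z_p[G],\Q_p[G])$. They show that this element vanishes if $A/K$ is semistable and $L/K$ is tamely ramified \cite[Theorem~4.10]{BKK}. The torsion subgroup is exactly the place where the $p$-adic congruences between different twists are recorded: for abelian $G$ it is the unit group of the maximal order of $\Q_p[G]$ modulo $\Z_p[G]^\times$. Kim, Tan, Trihan and Tsoi \cite{KTTT} have derived explicit formulas for individual twists, allowing weakly ramified extensions. For semistable $A$ and unramified $p$-adic Lie extensions there is a noncommutative main conjecture due to Trihan and Vauclair \cite{TV2}. We remove all conditions on reduction and ramification from \eqref{eq:BKK}.

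\begin{thm}\label{thm:intro}
Let $A$ be an abelian variety over a global function field $K$ and let $L/K$ be a finite Galois extension. The conjecture of Burns, Kakde and Kim holds for $A$ and $L/K$ if and only if the $\ell$-primary part of $\Sha(A/L)$ is finite for some prime $\ell$.
\end{thm}

The finiteness of $\Sha$ is part of the conjecture, and we do not prove it. It is known for constant abelian varieties \cite{Milne}, it descends along finite extensions, and it follows from non-vanishing of the $L$-function at $s=1$ \cite{KT}. This gives unconditional cases.

\begin{cor}
The conjecture holds for every finite Galois extension $L/K$ if $A$ becomes constant over some finite extension of $K$. For arbitrary $A$ it holds whenever $L(A/L,1)\neq0$.
\end{cor}

The proof starts from the description of the $p$-adic Selmer complex in \cite{KT} and \cite{BKK} as the fibre of a map $\iota-\varphi$ between two crystalline complexes, where $\varphi$ is the divided Frobenius. In the tame case these complexes are perfect over $\Z_p[G]$. In the wild case they are not, since their equivariant Euler characteristics involve Swan conductors. We show that it is enough for the \emph{morphism} $\varphi$ to factor through a perfect complex. To achieve this we impose vanishing of order $n$ along $S$. The obstruction to perfectness does not vanish for any $n$, but it is killed by the transition map from level $n+c$ to level $n$, for a constant $c$. The Frobenius maps level $n$ to level $pn$, so it has the desired factorisation once $n$ is large. That a Frobenius which contracts a filtration behaves like an operator of finite rank is an idea going back to Dwork; I have in mind its use by Anderson \cite{Anderson} and Taelman \cite{Taelman}.

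\emph{Outline.} Section~\ref{sec:K} contains the algebra of leading terms, and Section~\ref{sec:rank} extends it to morphisms that factor through perfect complexes. Selmer complexes are introduced in Section~\ref{sec:Selmer} and compared with syntomic complexes with modulus in Section~\ref{sec:syn}. The factorisation of the Frobenius is established in Section~\ref{sec:Frob}, and its characteristic function is computed in Section~\ref{sec:L}. Section~\ref{sec:main} completes the proof.

\section{Relative $\KTh$-Groups and Leading Terms}\label{sec:K}

Let $G$ be a finite group and put $R=\Z_p[G]$. We write $\Db(R)$ for the derived category of complexes with bounded, finitely generated cohomology. A subscript $\Q$ means tensoring with $\Q_p$, and $\fib(f)=\cone(f)[-1]$. For an irreducible representation $V_\psi$ of $G$ over $\overline{\Q}_p$ with character $\psi$ and an $R$-module $M$ we set
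$$
M^\psi=\Hom_G(V_\psi,\overline{\Q}_p\otimes_{\Z_p}M).
$$
The reduced norm identifies $\KTh_1(\Q_p[G])$ with the units of the centre of $\Q_p[G]$. It sends an automorphism of $M_\Q$ to the family of its determinants on the spaces $M^\psi$. Let
$$
\partial\colon\KTh_1(\Q_p[G])\to\KTh_0(R,\Q_p[G])
$$
be the boundary map.

Suppose that $C$ is a perfect complex, that $C_\Q$ is acyclic outside the degrees $1$ and $2$, and that $\beta\colon\HF^1(C)_\Q\to\HF^2(C)_\Q$ is an isomorphism. Then $\beta$ trivialises the determinant of $C_\Q$ and so defines an Euler characteristic $\chi(C,\beta)\in\KTh_0(R,\Q_p[G])$, see \cite{BB}. We normalise it so that a complex $d\colon C^1\to C^2$ of projective modules gives $-[C^1,d\oplus\beta,C^2]$. If $C_\Q$ is acyclic we write $\chi(C)$. For an exact triangle $C'\to C\to C''$ of perfect complexes with $C''_\Q$ acyclic one has
$$
\chi(C,\beta)=\chi(C',\beta)+\chi(C'').
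$$

Put $\Lambda=\Z_p[[1-t]]$. Let $\mathcal{C}$ be a complex of $\Lambda[G]$-modules and let $C$ be its derived reduction modulo $1-t$. The \emph{Bockstein map} $\beta\colon\HF^i(C)\to\HF^{i+1}(C)$ lifts a cocycle, applies the differential and divides by $1-t$.

\begin{defn}
A \emph{Frobenius pair} is a pair of morphisms $\iota,\varphi\colon I\to P$ in $\Db(R)$ such that $\iota_\Q$ is an isomorphism. It is \emph{perfect} if $I$ and $P$ are perfect. Its \emph{characteristic function} is the family
$$
z_\psi(t)=\prod_i\det\bigl(1-t\varphi\iota^{-1}\colon\HF^i(P)^\psi\bigr)^{(-1)^{i+1}}.
$$
We equip $\fib(\iota-\varphi)$ with the Bockstein map of $\fib(\iota-t\varphi\colon\Lambda\otimes I\to\Lambda\otimes P)$.
\end{defn}

Statements of the following kind underlie all leading term formulas over finite fields; see \cite{Burns} for the equivariant case.

\begin{prop}\label{prop:leading}
Let $(\iota,\varphi)$ be a perfect Frobenius pair and $C=\fib(\iota-\varphi)$. Assume that $C_\Q$ is acyclic outside the degrees $1$ and $2$ and that $\beta\colon\HF^1(C)_\Q\to\HF^2(C)_\Q$ is bijective. Then $z_\psi$ has a zero of order $r_\psi=\dim\HF^1(C)^\psi$ at $t=1$. The element $z^*\in\KTh_1(\Q_p[G])$ with components $\lim_{t\to1}(1-t)^{-r_\psi}z_\psi(t)$ satisfies
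$$
\partial z^*+\chi(C,\beta)+\chi(\cone\iota)=0.
$$
\end{prop}
\begin{proof}
Represent $\iota$ and $\varphi$ by maps between bounded complexes of finitely generated projective modules. The graded module underlying $\fib(\iota-t\varphi)$ does not depend on $t$. Hence $\chi(C,\beta)$ and $\chi(\fib\iota)=-\chi(\cone\iota)$ are defined by two trivialisations $\tau_\beta$ and $\tau_0$ of the same determinant, and they differ by $\partial(\tau_\beta/\tau_0)$.

We compute this ratio on $\psi$-parts. Over $\overline{\Q}_p(t)$ the complex $\fib(\iota-t\varphi)$ is acyclic, and the resulting trivialisation is $\tau(t)=z_\psi(t)^{-1}\tau_0$. Over the local ring at $t=1$ the complex is the direct sum of a contractible complex and a complex of two free modules of rank $r_\psi$ in the degrees $1$ and $2$, whose differential is congruent to $(1-t)\beta$ modulo $(1-t)^2$. Therefore $(1-t)^{r_\psi}\tau(t)$ is regular at $t=1$ with value $\tau_\beta$.
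\end{proof}

\section{Morphisms of Finite Rank}\label{sec:rank}

\begin{defn}
A morphism in $\Db(R)$ has \emph{finite rank} if it factors through a perfect complex. An inverse system $(M_n)_{n\geq1}$ in $\Db(R)$ is \emph{evanescent} if there is an integer $c$ such that $M_{n+c}\to M_n$ has finite rank for every $n$.
\end{defn}

A morphism has finite rank precisely when it vanishes in the Verdier quotient of $\Db(R)$ by the perfect complexes. The first part of the next lemma is the usual argument for ghost maps.

\begin{lem}\label{lem:evanescent}\quad
\begin{enumerate}
\item Let $M'_n\to M_n\to M''_n$ be an inverse system of exact triangles in $\Db(R)$. If $(M'_n)$ and $(M''_n)$ are evanescent, then so is $(M_n)$.
\item Let $(M_n)$ be an inverse system of $\Z_p$-flat complexes lying in $\Db(R)$. If $(M_n/p)$ is evanescent, then so is $(M_n)$.
\end{enumerate}
\end{lem}
\begin{proof}
We argue in the Verdier quotient. In (1), let $c'$ and $c''$ be constants for the outer systems. The map $M_{n+c'+c''}\to M_{n+c'}$ becomes zero in $M''_{n+c'}$, so it factors through $M'_{n+c'}$. The map from there to $M_n$ is zero.

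For (2), note that multiplication by $\#G$ on any $M\in\Db(R)$ factors through $R\otimes^{\mathbb{L}}_{\Z_p}M$, which is perfect. So if $\#G$ has $p$-adic valuation $a$, then $p^a$ is zero in the quotient category, and $M_n\to M_n/p^a$ is a split monomorphism there. By (1) the system $(M_n/p^a)$ is evanescent, say with constant $c$. The composite $M_{n+c}\to M_n\to M_n/p^a$ then vanishes, and hence so does its first factor.
\end{proof}

\begin{prop}\label{prop:replace}
Let $\iota,\varphi\colon I\to P$ be a Frobenius pair such that $\cone\iota$ is perfect and $\varphi$ has finite rank. Then there is a perfect Frobenius pair $(\iota',\varphi')$ with the same characteristic function and with
$$
\cone\iota'\cong\cone\iota,\qquad\fib(\iota'-t\varphi')\cong\fib(\iota-t\varphi),
$$
the second isomorphism holding over $\Lambda[G]$.
\end{prop}
\begin{proof}
Write $\varphi=ba$ with $a\colon I\to J$, $b\colon J\to P$ and $J$ perfect. After passing to projective resolutions and changing $\varphi$ by a homotopy, this is an identity of chain maps. Consider
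$$
\Theta(t)=\begin{pmatrix}\iota&tb\\a&1\end{pmatrix}\colon(I\oplus J)[t]\to(P\oplus J)[t].
$$
Row and column operations turn $\Theta(t)$ into $(\iota-t\varphi)\oplus1$. On the other hand, let $P'$ be the cone of $(\iota,a)\colon I\to P\oplus J$, and define $\iota',\varphi'\colon J\to P'$ by $\iota'=(0,1)$ and $\varphi'=(-b,0)$. Then $\cone\Theta(t)=\cone(\iota'-t\varphi')$. This gives the second isomorphism, and $t=0$ gives the first. Since $J$ and $\cone\iota'$ are perfect, so is $P'$.

Finally, $\HF^i(P')_\Q$ is the cokernel of $(\iota,a)$ on rational cohomology, and the inverse of $\iota'$ is $(x,y)\mapsto y-a\iota^{-1}x$. So $\iota'^{-1}\varphi'=a\iota^{-1}b$, and $\det(1-ta\iota^{-1}b)=\det(1-tba\iota^{-1})$ on each $\psi$-part.
\end{proof}

\section{Lattices and Selmer Complexes}\label{sec:Selmer}

We return to the notation of the introduction and regard all schemes as schemes over $\FF_p$. Let $\pi\colon Y\to X$ be the covering of curves given by $L/K$. Put $U=X\setminus S$ and $U_L=\pi^{-1}(U)$. The abelian scheme over $U$ extending $A$ is again called $A$. Let $K_S=\prod_{v\in S}K_v$ and $L_S=L\otimes_KK_S$, with rings of integers $\OO_S$ and $\OO_{L,S}$. Fix $\varpi\in\OO_S$ whose components are uniformisers.

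\begin{defn}
Let $\mathcal{F}$ be a $G$-equivariant vector bundle on $U_L$. A \emph{lattice} for $\mathcal{F}$ is a $G$-stable, open, finitely generated $\OO_S$-submodule $M$ of $\mathcal{F}\otimes L_S$. It is \emph{projective} if it is projective over $\OO_S[G]$. We set
$$
\RG(M)=\fib\bigl(\Gamma(U_L,\mathcal{F})\oplus M\to\mathcal{F}\otimes L_S\bigr).
$$
\end{defn}

This complex computes the cohomology of the vector bundle on $X$ obtained by gluing $M$ to $\pi_*\mathcal{F}$.

\begin{lem}\label{lem:lattice}
Every lattice contains a projective lattice. If $M$ is projective, then $\RG(M)$ is perfect over $R$. For any lattice $M$, the system $(\RG(\varpi^nM))_n$ is evanescent.
\end{lem}
\begin{proof}
The bundle $\mathcal{F}$ descends to $U$. So $\Gamma(U_L,\mathcal{F})$ is projective over $\OO(U)[G]$, and $\mathcal{F}\otimes L_S$ is free over $K_S[G]$ by the normal basis theorem. The latter gives a free lattice $M'$ with $\varpi^cM\subset M'\subset M$ for some $c$. For a projective lattice, $\RG$ is a bounded complex of projective $\FF_p[G]$-modules with finite cohomology. It is therefore perfect over $\FF_p[G]$, and hence over $R$. The transition map $\RG(\varpi^{n+c}M)\to\RG(\varpi^nM)$ factors through $\RG(\varpi^nM')$.
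\end{proof}

From now on a lattice is a lattice for $\Lie A$, unless we say otherwise. A system of local parameters of $A/K$ at the origin gives a $G$-equivariant analytic chart $e$, tangent to the identity, from a neighbourhood of $0$ in $\Lie A\otimes L_S$ to $A(L_S)$. For a lattice $M$ and large $n$ we put
$$
V_n(M)=e(\varpi^nM).
$$
Let $\mathcal{A}$ be the N\'eron model of $A$ over $Y$ and let $M_0=\Lie\mathcal{A}\otimes\OO_{L,S}$.

\begin{lem}\label{lem:chart}
Let $M'\subset M$ be lattices. The following holds for all large $n$.
\begin{enumerate}
\item $V_n(M)$ is an open pro-$p$ $G$-submodule of $A(L_S)$, and $e$ induces an isomorphism $\varpi^nM/\varpi^nM'\cong V_n(M)/V_n(M')$.
\item If $M$ is projective, then $V_n(M)$ is cohomologically trivial.
\item $V_n(M)^N=V_n(M^N)$ for every normal subgroup $N$ of $G$.
\item $V_n(M_0)$ is the kernel of $\mathcal{A}(\OO_{L,S})\to\mathcal{A}(\OO_{L,S}/\varpi^n)$.
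\end{enumerate}
\end{lem}
\begin{proof}
In the chart the group law is $x+y+O(|x||y|)$, and for $x,y\in\varpi^nM$ the error lies in $\varpi^nM'$ if $n$ is large. This proves (1). In particular, $V_n(M)$ has a complete filtration with all quotients isomorphic to $M/\varpi M$, which gives (2). Part (3) holds because $e$ is defined over $K_S$. For (4), use formal coordinates of $\mathcal{A}$ as a second chart. The change of charts is $x+O(|x|^2)$, so it preserves $\varpi^nM_0$ for large $n$.
\end{proof}

For a $p$-divisible group $H$, we write $\RG(-,T_pH)$ for the derived limit of the flat cohomology of the groups $H[p^a]$. One has $\HF^0(L_S,T_pA)=0$, and the Kummer map embeds each pro-$p$ subgroup of $A(L_S)$ in $\HF^1(L_S,T_pA)$.

\begin{defn}
The \emph{Selmer complex} of an open pro-$p$ $G$-submodule $V$ of $A(L_S)$ is
$$
C(V)=\fib\bigl(\RG(U_L,T_pA)\oplus V[-1]\to\RG(L_S,T_pA)\bigr).
$$
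\end{defn}

For $V'\subset V$ there is an exact triangle
\begin{equation}\label{eq:change}
C(V')\to C(V)\to(V/V')[-1].
\end{equation}
In particular, $C(V)_\Q$ does not depend on $V$.

Let $k_r$ be the extension of $\FF_p$ of degree $p^r$. We identify $\Lambda$ with the Iwasawa algebra of $\bigcup_rk_r$ over $\FF_p$, letting $t$ correspond to the arithmetic Frobenius. For $V=V_n(M)$ we can form the Selmer complex of $V_n(M\otimes k_r)$ over $L\otimes k_r$. The derived limit under corestriction is a complex $\mathcal{C}(V)$ of $\Lambda[G]$-modules. Its reduction modulo $1-t$ is $C(V)$, because $V_n(M\otimes k_r)$ is cohomologically trivial for $\Gal(k_r/\FF_p)$. The resulting Bockstein map
$$
\beta\colon\HF^1(C(V))_\Q\to\HF^2(C(V))_\Q
$$
is independent of $M$ and $n$, and we use it for every $V$. It is the cup product with a fixed generator of $\HF^1(\FF_p,\Z_p)$.

\begin{prop}\label{prop:Selmer}\quad
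\begin{enumerate}
\item $C(V)$ lies in $\Db(R)$.
\item If $V$ is cohomologically trivial, then $C(V)$ is perfect, and for every subgroup $N$ of $G$ the complex $\RG(N,C(V))$ is the Selmer complex of $V^N$ over $L^N$.
\item If $\Sha(A/L)$ is finite, then the only cohomology groups of $C(V)_\Q$ are $A(L)\otimes\Q_p$ in degree $1$ and $\Hom(A^t(L),\Q_p)$ in degree $2$. Up to sign, $\beta$ is the N\'eron--Tate pairing divided by $\log p$. In particular, it is bijective.
\end{enumerate}
\end{prop}
\begin{proof}
For (1) and (3) see \cite[\S\S2, 3, 6]{KT} and \cite[\S\S3, 4]{BKK}; the arithmetic cohomology complex used there is $C(V)\otimes^{\mathbb{L}}\Q_p/\Z_p$. The descent statement in (2) follows from the Hochschild--Serre isomorphisms for $U_L$ and $L_S$ and from $\RG(N,V)=V^N$. It shows that $\RG(N,C(V))$ is bounded for all $N$. So all Tate cohomology groups of $C(V)$ vanish and $C(V)$ is perfect; compare \cite[Proposition~3.7]{BKK}.
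\end{proof}

\section{Syntomic Complexes with Modulus}\label{sec:syn}

In Sections~\ref{sec:syn}--\ref{sec:L} we assume that $A$ is semistable over $L$. Nothing is assumed over $K$. Let $\Delta=\pi^*S$ be the divisor on $Y$ cut out by $\varpi$, and let $E$ be its support. We give $Y$ the log structure defined by $E$. For $w\in E$, let $\hat A$ be the formal group of $\mathcal{A}$ over the completed local ring $\OO_w$. By semistability it comes from a connected $p$-divisible group $H_w$.

We write $D(H)$ for the covariant Dieudonn\'e crystal of a $p$-divisible group $H$. Let $D$ be the logarithmic Dieudonn\'e crystal of $A$ on $Y$ over $\Z_p$, with Frobenius $F$. It is constructed from Raynaud's uniformisation in \cite[\S4]{KT}; see also \cite[\S8]{TV}. The construction is canonical, so $D$ is $G$-equivariant. We need the following properties, for which we refer to \cite[\S\S4, 5]{KT}.

\begin{enumerate}
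\item[(D1)] $D$ is locally free of finite rank and restricts to $D(A[p^\infty])$ on $U_L$. There is a canonical surjection from $D$ to $\Lie\mathcal{A}$, and $F$ is divisible by $p$ on its kernel.
\item[(D2)] The inclusion $H_w\to A[p^\infty]$ over $L_w$ extends to a morphism $D(H_w)\to D$ over $\OO_w$. It is compatible with $F$ and with the surjections onto $\Lie H_w=\Lie\mathcal{A}\otimes\OO_w$.
\item[(D3)] The log crystalline cohomology of $D(-E)$ is rationally the rigid cohomology with compact support on $U_L$. Hence, by the trace formula of \cite{ELS}, the alternating trace of $F^r$ on it is $\sum_{y\in U_L(\FF_{p^r})}a(y)$, where $a(y)\in\Z$ is the trace of the Frobenius endomorphism of $A_y$ over $\FF_{p^r}$.
\end{enumerate}

Let $B$ be one of the rings $\OO(U_L)$, $\OO_{L,S}$, $L_S$, or a factor of one of them, and let $\dd$ be an effective divisor supported on $E$. Embed $\Spec B$ in a $p$-adic formal log scheme that has local finite $p$-bases and a lift of Frobenius. The logarithmic divided power envelope is flat over $\Z_p$. Let $P(B,\dd)$ be the de Rham complex of $D(-\dd)$ on this envelope, and let $I(B,\dd)$ be the kernel of its surjection onto $\Lie\mathcal{A}(-\dd)\otimes B$, placed in degree $0$. These complexes decrease as $\dd$ grows. We have the inclusion and the divided Frobenius
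\begin{equation}\label{eq:contract}
\iota\colon I(B,\dd)\to P(B,\dd),\qquad\varphi=F/p\colon I(B,\dd)\to P(B,p\dd)\subset P(B,\dd).
\end{equation}
The factor $p$ in $p\dd$ appears because the lift of Frobenius raises a local equation of $E$ to its $p$-th power, up to a unit. Set $\Syn(B,\dd)=\fib(\iota-\varphi)$. We drop $\dd$ from the notation for $\OO(U_L)$ and $L_S$, where it plays no role. Up to canonical quasi-isomorphism these complexes do not depend on the embedding \cite[\S5]{KT}, \cite[\S5]{TV}.

The three schemes $U_L$, $\Spec\OO_{L,S}$ and $\Spec L_S$, with the natural maps and the action of $G$, form a finite category. Choose an ambient formal scheme for each object. Then embed each object diagonally in the product, over all arrows leaving it, of the ambient schemes of the targets. With this choice $G$ and the restriction maps act on the complexes themselves and commute with $\iota$ and $\varphi$.

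\begin{defn}
For $n\geq1$ let
$$
P_n=\fib\bigl(P(\OO(U_L))\oplus P(\OO_{L,S},n\Delta)\to P(L_S)\bigr),
$$
and define $I_n\subset P_n$ in the same way.
\end{defn}

The complex $P_n$ is $p$-adically complete. By formal gluing, $P_n/p$ computes the logarithmic de Rham cohomology of $D(-n\Delta)$ on $Y$. So $P_n$ computes the log crystalline cohomology of $D(-n\Delta)$ and lies in $\Db(R)$. By construction,
\begin{equation}\label{eq:coker}
P_n/I_n=\RG(\varpi^nM_0).
\end{equation}
Thus $\iota,\varphi\colon I_n\to P_n$ is a Frobenius pair.

For a $p$-divisible group $H$ over $B$, the same construction with $D(H)$, without log structure and without divisor, gives a complex $\Syn_H(B)$. Here we also allow $B$ to be a finite field. For odd $p$ the next statement is due to Trihan and Vauclair \cite[Theorem~1.1]{TV}. We deduce it for all $p$ from the work of Ansch\"utz and Le~Bras.

\begin{prop}\label{prop:comparison}
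There is a quasi-isomorphism $\RG(B,T_pH)\simeq\Syn_H(B)$, functorial in $B$ and $H$.
\end{prop}
\begin{proof}
The quasi-regular semiperfect $B$-algebras $B'$ form a basis of the quasi-syntomic site of $B$, and crystalline cohomology satisfies descent for this topology \cite[\S\S4, 8]{BMS}. Let $\mathcal{D}(B')$ be the value of $D(H)$ on $A_{\mathrm{crys}}(B')$, and let $\mathcal{D}^0(B')$ be the kernel of its map to $\Lie H\otimes B'$. It suffices to construct a functorial exact sequence of sheaves
$$
0\to T_pH\to\mathcal{D}^0\xrightarrow{1-\varphi}\mathcal{D}\to0.
$$
By \cite[\S4.3 and Theorem~4.74]{ALB}, the Dieudonn\'e functor is an equivalence between $p$-divisible groups over $B'$ and admissible Dieudonn\'e modules over $A_{\mathrm{crys}}(B')$, and $\mathcal{D}^0(B')=F^{-1}(p\mathcal{D}(B'))$. Full faithfulness identifies $T_pH(B')=\Hom(\Q_p/\Z_p,H_{B'})$ with the kernel of $F-p$.

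To see surjectivity, let $y\in\mathcal{D}(B')$. Adjoin to $\mathcal{D}(B')$ a free generator $u$ with $Fu=p(u+y)$. The result is admissible, since its Frobenius is that of $D(H\oplus\Q_p/\Z_p)$ followed by a linear automorphism. So it comes from a $p$-divisible group $H'$ with a map to $\Q_p/\Z_p$. This map is an epimorphism, as one checks on geometric fibres. Hence $1\in\Z_p$ lifts to $T_pH'$ over a quasi-syntomic covering. The lift has the form $u+x$ with $F(u+x)=p(u+x)$, which means $x-\varphi x=y$.
\end{proof}

We now identify the local condition imposed by the modulus. Let $\mm$ be the maximal ideal of $\OO_w$, and abbreviate $\Syn(\OO_w,mw)$ to $\Syn(m)$.

\begin{lem}\label{lem:local}
Let $m\geq1$.
\begin{enumerate}
\item For $m\leq m'\leq pm$, the map to the Lie algebra induces a quasi-isomorphism
$$
\Syn(m)/\Syn(m')\simeq(\Lie\mathcal{A}\otimes\mm^m/\mm^{m'})[-1].
$$
\item $\Syn(m)$ is acyclic outside degree $1$. Its first cohomology group maps isomorphically onto the subgroup $\hat A(\mm^m)$ of $\HF^1(\Syn(L_w))=\HF^1(L_w,T_pA)$.
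\end{enumerate}
\end{lem}
\begin{proof}
By \eqref{eq:contract}, $\varphi$ is zero on the quotient in (1). So this quotient is the fibre of $\iota$, which proves (1).

For (2), write $\OO_w=k[[z]]$ and compute with the lift $W(k)[[z]]$ and the Frobenius $z\mapsto z^p$. If $\mathfrak{D}$ is the value of the crystal on this lift, then
$$
P(\OO_w,mw)=[z^m\mathfrak{D}\to z^m\mathfrak{D}\,dz/z].
$$
Hence $\Syn(m)$ is the limit of its quotients by the $\Syn(m')$. By (1) it has cohomology only in degree $1$, and $\HF^1(\Syn(m))$ is a subgroup of $\HF^1(\Syn(1))$ of index $\#(\Lie\mathcal{A}\otimes\mm/\mm^m)$.

All of this applies equally to the complexes $\Syn_H(m)$ formed with $D(H)$ in place of $D$, for a $p$-divisible group $H$ over $\OO_w$. Take $H=H_w$. By (D2) and (1), the map $\Syn_H(m)\to\Syn(m)$ is a quasi-isomorphism. Moreover, $\Syn_H(1)$ is the kernel of the surjection $\Syn_H(\OO_w)\to\Syn_H(k)$. The target is acyclic by Proposition~\ref{prop:comparison}, because $H$ is connected and $k$ is perfect. The same proposition and the Kummer sequence of $\hat A$ give
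$$
\HF^1(\Syn(1))=\HF^1(\OO_w,T_pH)=\hat A(\mm).
$$
By functoriality, the map from this group to $\HF^1(L_w,T_pA)$ is the Kummer map. This proves (2) for $m=1$.

For general $m$, the subgroups $\HF^1(\Syn_H(m))$ and $\hat A(\mm^m)$ of $\hat A(\mm)$ have the same finite index. So it suffices to show that the first contains the second. Let $x\in\hat A(\mm^m)$, and let
$$
0\to H\to H'\to\Q_p/\Z_p\to0
$$
be the extension over $\OO_w$ given by the $p$-power division points of $x$. The Kummer class of $x$ dies in $\HF^1(\OO_w,T_pH')$. By functoriality it therefore lies in the image of the connecting map
$$
\delta\colon\HF^0(\Syn_{\Q_p/\Z_p}(\OO_w))\to\HF^1(\Syn_H(\OO_w)).
$$
Now consider the quotient $\Syn_H(\OO_w)/\Syn_H(m)$. It is built from the $p$-torsion free complex
$$
\mathfrak{D}/z^m\mathfrak{D}\to(\mathfrak{D}/z^{m-1}\mathfrak{D})\,dz,
$$
where $\mathfrak{D}$ now refers to $D(H)$, together with its Frobenius and its map to $\Lie H/\mm^m$. Since $W(k)[z]/(z^m)$ is a divided power thickening of $\OO_w/\mm^m$, these data depend functorially on the reduction of $H$ modulo $\mm^m$. The same holds for $H'$ and $\Q_p/\Z_p$. The extension $H'$ splits modulo $\mm^m$, because $x$ vanishes there. So the short exact sequence of the three quotient complexes splits. Hence the image of $\delta$ dies in $\HF^1(\Syn_H(\OO_w)/\Syn_H(m))$, and $x$ lies in $\HF^1(\Syn_H(m))$.
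\end{proof}

Put $\hat A_n=\prod_{w\in E}\hat A(\varpi^n\OO_w)$. For large $n$ this is $V_n(M_0)$, by Lemma~\ref{lem:chart}. Lemma~\ref{lem:local} gives an isomorphism $\Syn(\OO_{L,S},n\Delta)\simeq\hat A_n[-1]$. It is $G$-equivariant, since it identifies two submodules of $\HF^1(L_S,T_pA)$.

\begin{prop}\label{prop:global}
For large $n$ there is an isomorphism
$$
\fib(\iota-\varphi\colon I_n\to P_n)\cong C(\hat A_n)
$$
in $\Db(R)$. It is compatible with the Bockstein maps and with the projections of both sides to $\hat A_n[-1]$.
\end{prop}
\begin{proof}
The left-hand side is the fibre of
$$
\Syn(\OO(U_L))\oplus\Syn(\OO_{L,S},n\Delta)\to\Syn(L_S).
$$
Proposition~\ref{prop:comparison} and Lemma~\ref{lem:local} identify this map with the one that defines $C(\hat A_n)$. The same holds over each $k_r$. The identifications commute with $G\times\Gal(k_r/\FF_p)$ and with corestriction, as they come from an exact sequence of sheaves.

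Over $k_r$ the crystalline complexes are tensored with $W(k_r)$, and $\varphi$ becomes $\varphi\otimes\sigma$, where $\sigma$ is the Frobenius of $W(k_r)$. The limit of the $W(k_r)$ under the trace maps is a free $\Lambda$-module of rank one on which $\sigma$ acts as $t$. So in the limit we obtain $\fib(\iota-t\varphi)\cong\mathcal{C}(\hat A_n)$, compatibly with the projections to the local terms. Reduce this isomorphism modulo $1-t$.
\end{proof}

\section{On the Rank of the Frobenius}\label{sec:Frob}

\begin{prop}\label{prop:key}
The system $(P_n)$ is evanescent. Consequently, for each $c\geq0$ and all large $n$, the morphism
$$
\varphi\colon I_n\to P_{n+c}
$$
has finite rank.
\end{prop}
\begin{proof}
Let $D_Y$ be the vector bundle on $Y$ given by $D$. The natural quasi-isomorphism from $P_n/p$ to logarithmic de Rham cohomology gives exact triangles
$$
\RG\bigl(Y,D_Y\otimes\Omega^1_Y(\log E)(-n\Delta)\bigr)[-1]\to P_n/p\to\RG\bigl(Y,D_Y(-n\Delta)\bigr)
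$$
in $\Db(R)$, compatible with $n$. Up to shift, each outer system has the form $(\RG(\varpi^nM))_n$, where $M$ is the completion along $E$ of a fixed equivariant vector bundle. So both are evanescent by Lemma~\ref{lem:lattice}. By Lemma~\ref{lem:evanescent}, $(P_n/p)$ and then $(P_n)$ are evanescent. Let $c_0$ be a constant for the latter.

By \eqref{eq:contract}, $\varphi$ maps $I_n$ to $P_{pn}$. If $(p-1)n\geq c+c_0$, then $\varphi$ factors as
$$
I_n\to P_{pn}\to P_{n+c+c_0}\to P_{n+c},
$$
and the last arrow has finite rank.
\end{proof}

\section{$L$-Functions}\label{sec:L}

For $x\in U(\FF_{p^r})$, let $\Phi_x$ be the conjugacy class in $G$ of the geometric Frobenius of $\FF_{p^r}$ at $x$. As before, $a(x)$ is the trace of the Frobenius endomorphism of $A_x$. The following definition does not need semistability.

\begin{defn}
For a character $\psi$ of $G$ we set
$$
Z_\psi(t)=\exp\sum_{r\geq1}\frac{(t/p)^r}{r}\sum_{x\in U(\FF_{p^r})}\psi(\Phi_x^{-1})\,a(x).
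$$
\end{defn}

If $\psi$ is a complex character with contragredient $\check\psi$, then $Z_\psi(p^{1-s})$ is the $L$-function of $V_{\check\psi}\otimes\HF^1(A)$ without the Euler factors in $S$. The function $Z_\psi$ is unchanged by inflation of $\psi$.

\begin{prop}\label{prop:L}
For every $n\geq1$, the characteristic function of $\iota,\varphi\colon I_n\to P_n$ is $(Z_\psi)_\psi$.
\end{prop}
\begin{proof}
On rational cohomology $\varphi\iota^{-1}=F/p$. Let $P$ be defined like $P_n$, but with the divisor $E$. Then $P_n\subset P$, and a power of $F$ maps $P$ into $P_n$. So for $g\in G$ and $r\geq1$ the operator $gF^r$ has the same alternating trace on $P_n$ and on $P$. We claim that this trace is
\begin{equation}\label{eq:trace}
\Tr(gF^r)=\sum_ya(\pi(y)),
\end{equation}
where $y$ runs through the points of $U_L(\overline{\FF}_p)$ with $y(gf)^{p^r}=y(f)$ for all $f\in\OO(U_L)$, and $\pi(y)$ is regarded as a point of $U(\FF_{p^r})$.

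We use the standard twisting argument. Let $d$ be the order of $g$, let $k=\FF_{p^{rd}}$, and let $Y'$ be the quotient of $Y\otimes k$ by the free action of $g\otimes\sigma^{-r}$. The pullback of $A$ to $Y'$ is semistable. The complex $P$ for $Y'$ is the complex of invariants of $g\otimes\sigma^{-r}$ in $P\otimes W(k)$. On it the $r$-th power of the Frobenius $F\otimes\sigma$ equals $gF^r\otimes1$, whose trace over $\Q_p$ is $r\Tr(gF^r)$. The points of $Y'(\FF_{p^r})$ above $U$ consist of $r$ copies of the set of $y$ in \eqref{eq:trace}. So \eqref{eq:trace} is (D3) for the components of $Y'$.

Each of the $\#G$ points $y$ above a given $x\in U(\FF_{p^r})$ occurs in \eqref{eq:trace} for exactly one $g$, and this $g$ lies in $\Phi_x$. Hence the trace of $F^r$ on the $\psi$-part of $P$ is
$$
\frac1{\#G}\sum_{g\in G}\psi(g^{-1})\Tr(gF^r)=\sum_{x\in U(\FF_{p^r})}\psi(\Phi_x^{-1})\,a(x).
$$
The claim follows on taking the logarithm of the characteristic function.
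\end{proof}

\section{The leading term formula}\label{sec:main}

We drop the assumption of semistability. The following is the $p$-primary part of the formula.

\begin{thm}[Leading term formula]\label{thm:main}
Assume that $\Sha(A/L)$ is finite. Then $Z_\psi$ has a zero of order $r_\psi=\dim(A(L)\otimes\Z_p)^\psi$ at $t=1$. Let $Z^*\in\KTh_1(\Q_p[G])$ have the components $\lim_{t\to1}(1-t)^{-r_\psi}Z_\psi(t)$. For every projective lattice $M$ and all large $n$,
$$
\partial Z^*+\chi\bigl(C(V_n(M)),\beta\bigr)+\chi\bigl(\RG(\varpi^nM)\bigr)=0
$$
in $\KTh_0(\Z_p[G],\Q_p[G])$.
\end{thm}

We need three lemmas.

\begin{lem}\label{lem:independent}
The left-hand side of this formula is the same for all projective lattices $M$ and all large $n$.
\end{lem}
\begin{proof}
Any two projective lattices contain a third, and $V_{n+1}(M)=V_n(\varpi M)$. So it suffices to compare projective lattices $M'\subset M$ for the same large $n$. Put $Q=\varpi^nM/\varpi^nM'$. By \eqref{eq:change} and Lemma~\ref{lem:chart}, passing from $M'$ to $M$ adds $\chi(Q[-1])$ to the second term. It adds $\chi(Q)$ to the third.
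\end{proof}

\begin{defn}
Let $M$ be a projective lattice and let $n$ be large. A \emph{perfect model} for $(M,n)$ consists of a perfect Frobenius pair $(\iota,\varphi)$ and cohomologically trivial open pro-$p$ $G$-submodules $W$ and $V'\subset W\cap V_n(M)$ of $A(L_S)$ such that
\begin{enumerate}
\item the characteristic function of the pair is $(Z_\psi)_\psi$,
\item $\cone\iota\cong\RG(\varpi^nM)$,
\item $\fib(\iota-\varphi)\cong C(W)$, compatibly with the Bockstein maps on rational cohomology,
\item $W/V'\cong V_n(M)/V'$ as $G$-modules.
\end{enumerate}
\end{defn}

The next two lemmas do not assume the finiteness of $\Sha$.

\begin{lem}\label{lem:semistable}
If $A$ is semistable over $L$, then $(M,n)$ has a perfect model for every projective lattice $M$ and all large $n$.
\end{lem}
\begin{proof}
After multiplying $M$ by a power of $\varpi$, we may assume that $\varpi^cM_0\subset M\subset M_0$ for some $c$. Let $Q=\varpi^nM_0/\varpi^nM$, and let $P'$ be the kernel of the surjection
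$$
P_n\to P(\OO_{L,S},n\Delta)\to\varpi^nM_0\to Q.
$$
Then $P'$ contains $I_n$ and $P_{n+c}$. By \eqref{eq:coker}, $P'/I_n=\RG(\varpi^nM)$, which is perfect. By Proposition~\ref{prop:key}, the morphism $\varphi\colon I_n\to P_{n+c}\to P'$ has finite rank for large $n$. So Proposition~\ref{prop:replace} applies to $\iota,\varphi\colon I_n\to P'$ and yields a perfect pair. This pair satisfies (2). It satisfies (1) by Proposition~\ref{prop:L}, since $P'_\Q=(P_n)_\Q$.

Next, consider the exact triangle
$$
\fib(\iota-\varphi\colon I_n\to P')\to\fib(\iota-\varphi\colon I_n\to P_n)\to Q[-1].
$$
Its second arrow factors through $\Syn(\OO_{L,S},n\Delta)\simeq\hat A_n[-1]$. By Lemma~\ref{lem:local} the induced homomorphism is a composite
$$
\hat A_n\to\hat A_n/\hat A_{n+c}\cong\varpi^nM_0/\varpi^{n+c}M_0\to Q.
$$
It is therefore surjective, and its kernel $W$ contains $\hat A_{n+c}$. Proposition~\ref{prop:global} and \eqref{eq:change} identify the first term of the triangle with $C(W)$. The first arrow is a rational isomorphism induced by a morphism of Frobenius pairs, so it respects the Bockstein maps. This proves (3). It also shows that $C(W)$ is perfect.

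The middle isomorphism above comes from crystalline cohomology. We have not compared it with the chart $e$, so we do not know that $W=V_n(M)$, and we argue as follows instead. Let $V'=V_{n+c}(M)$. It is cohomologically trivial and lies in $\hat A_{n+c}$, hence in $W$. By Lemma~\ref{lem:chart},
$$
\hat A_n/V'\cong\varpi^nM_0/\varpi^{n+c}M
$$
for large $n$, so $W/V'$ is killed by $p$. Since $C(V')$ and $C(W)$ are perfect, \eqref{eq:change} shows that $W/V'$ has finite projective dimension over $R$. Thus $W/V'$ and $W$ are cohomologically trivial, and $W/V'$ is a projective $\FF_p[G]$-module. In the Grothendieck group of finite $\FF_p[G]$-modules,
$$
[W/V']=[\hat A_n/V']-[Q]=[\varpi^nM/\varpi^{n+c}M].
$$
The module $\varpi^nM/\varpi^{n+c}M\cong V_n(M)/V'$ is projective over $\FF_p[G]$ as well. Projective $\FF_p[G]$-modules with the same composition factors are isomorphic \cite[\S16.1]{Serre}, and (4) follows.
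\end{proof}

\begin{lem}\label{lem:general}
For arbitrary $A$ and $L/K$ there is a projective lattice $M$ such that $(M,n)$ has a perfect model for all large $n$.
\end{lem}
\begin{proof}
Choose an odd prime $\ell\neq p$ and let $\tilde L=L(A[\ell])$. This field is Galois over $K$ and unramified over $U$, and $A$ is semistable over it by Raynaud's criterion. Let $N=\Gal(\tilde L/L)$. Take a projective lattice $\tilde M$ over $\tilde L$ and a perfect model for $(\tilde M,n)$. Then $M=\tilde M^N$ is a projective lattice over $L$.

Apply $\RG(N,-)$ to the model. This functor sends perfect complexes to perfect complexes of $\Z_p[G]$-modules. On cohomologically trivial modules and on rational cohomology it is the exact functor of $N$-invariants. So (1) is preserved because $Z_\psi$ is unchanged by inflation, and (2) is preserved termwise. Condition (3) is preserved by Proposition~\ref{prop:Selmer}(2), and (4) by Lemma~\ref{lem:chart}(3).
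\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take a perfect model as in Lemma~\ref{lem:general}. By Proposition~\ref{prop:Selmer}(3) we may apply Proposition~\ref{prop:leading} to it. This gives the order of vanishing and the equation
$$
\partial Z^*+\chi(C(W),\beta)+\chi(\RG(\varpi^nM))=0.
$$
By \eqref{eq:change} and condition (4),
$$
\chi(C(W),\beta)=\chi(C(V'),\beta)+\chi((W/V')[-1])=\chi(C(V_n(M)),\beta).
$$
So the formula holds for this $M$, and by Lemma~\ref{lem:independent} it holds for all projective lattices.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:intro}]
The conjecture includes the finiteness of $\Sha(A/L)$. Conversely, if one primary component is finite, then the whole group is \cite{KT}. By \cite[Theorem~4.10]{BKK} it remains to prove the $p$-primary component of \eqref{eq:BKK}. Its validity does not depend on the choice of $S$ and $V$ \cite[\S5]{BKK}. So we may take $V=V_n(M)$ with $n$ large, and $\mathcal{E}$ is then the bundle defined by $\varpi^nM$.

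The $p$-adic completion of the Selmer complex of \cite{BKK} is the dual complex $\mathrm{R}\!\Hom_{\Z_p}(C(V),\Z_p)[-2]$, and $\chi_G^{\mathrm{coh}}$ is the Euler characteristic of the Pontryagin dual of $\RG(\varpi^nM)$. Duality induces the involution $[P,\lambda,P']\mapsto[P'^*,\lambda^*,P^*]$ of $\KTh_0(R,\Q_p[G])$. It interchanges the components $\psi$ and $\check\psi$ of $Z^*$. It sends $\chi(\RG(\varpi^nM))$ to $\chi_G^{\mathrm{coh}}$, and $-\chi(C(V),\beta)$ to the Euler characteristic of the dual complex, trivialised by the transpose of $\beta$. Since $1-p^{1-s}=(s-1)\log p+\dotsb$, the powers of $\log p$ in the leading terms cancel those in the height pairing. The term $\chi_G^{\mathrm{sgn}}$ replaces the height pairing by the cup product. Thus the $p$-primary component of \eqref{eq:BKK} is the dual of the formula of Theorem~\ref{thm:main}, with $\varepsilon\beta$ in place of $\beta$. Here $\varepsilon=\pm1$ depends only on sign conventions for the Frobenius, cup products and shifts, and not on $A$ or $L/K$.

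One example is enough to see that $\varepsilon=1$. Replacing $\beta$ by $-\beta$ changes the formula by $\partial u$, where $u$ is the class of the automorphism $-1$ of $A(L)\otimes\Q_p$. Take a general pencil of plane cubics over $\overline{\FF}_p$ through the union of a smooth conic and a transversal line. The cubics that are not integral or have a singularity other than a node form a set of codimension $2$, so all other members of the pencil are smooth or integral and nodal. Blowing up the base points gives a semistable rational elliptic surface. Its Mordell--Weil rank is $7$, by the Shioda--Tate formula. Define the surface and all its sections over a finite field, let $A$ be the generic fibre, and let $L/K$ be the constant extension of degree $p^2$.

The surface is rational, so $\Sha(A/L)$ is finite. Hence Theorem~\ref{thm:main} applies. So does the semistable and tame case of \cite[Theorem~4.10]{BKK}, and the formula holds both with $\beta$ and with $\varepsilon\beta$. But in this example
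$$
u=1-2p^{-2}\sum_{g\in G}g
$$
does not lie in $\Z_p[G]$, so $\partial u\neq0$. Therefore $\varepsilon=1$.
\end{proof}

\begin{rem}
Perfect models exist unconditionally, and the finiteness of $\Sha$ enters Theorem~\ref{thm:main} only through Proposition~\ref{prop:Selmer}(3). In particular, the auxiliary field $\tilde L$ of Lemma~\ref{lem:general} costs nothing: no finiteness is needed over it, and it may be wildly ramified over $K$.
\end{rem}

\end{document}
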